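# The harmonic measure of balls in high-dimensional critical percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the point at which simple random walk on a large critical percolation cluster of $\mathbb Z^d$, in high dimensions, first leaves a ball. A ball of radius $n$ for the chemical distance has about $n$ boundary points. We prove that its harmonic measure is essentially carried by $n^{\beta_1}$ of them, where $\beta_1\approx0.78$ is the exponent found by Curien and Le Gall for Galton-Watson trees. A box of radius $n$ has about $n^2$ accessible boundary points. We prove that its harmonic measure is essentially carried by $n^{\beta_2}$ of them, where $\beta_2\in(0,2)$ is a new constant defined by the one-dimensional Brownian snake. Neither exponent depends on the dimension or on the range of the model. Both results also hold for the incipient infinite cluster.

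**AMS Classification Numbers.** 60K35, 60K37, 60J80, 82B43.

## 1 Introduction

Harmonic measure on a fractal boundary tends to live on a small part of it. In the plane this is a theorem of Makarov [Ma], and for supercritical Galton-Watson trees it is due to Lyons, Pemantle and Peres [LPP]. Curien and Le Gall [CLG] treated critical trees with finite variance. They found a constant $\beta\approx0.78$, the same for all offspring laws, such that the hitting distribution of generation $n$ is essentially supported on $n^\beta$ vertices. Lin [Li1] obtained the corresponding exponents for offspring laws attracted to a stable law, and later studied the mass of a typical vertex [Li2].

These works rest on the independence of disjoint subtrees. Critical trees are the mean-field model of critical percolation, so one would like to know whether the exponent $\beta$ is also present on the lattice, where this independence fails. We prove that it is. We also treat the exit distribution from a box, which is the lattice version of the classical harmonic measure and has an exponent of its own.

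We consider critical bond percolation on $\mathbb Z^d$, with an edge between $u$ and $v$ when $0<\|u-v\|_1\le L$. We make the usual assumption of the lace expansion, in the form used in [BH]: either $d$ is large enough, or $d>6$ and $L$ is large enough. Let $\mathcal K$ be the cluster of the origin and $\mathsf d$ its graph (or chemical) distance. Write $|\cdot|$ for the supremum norm. Two problems are treated together, and are indexed by $a\in\{1,2\}$.

* If $a=1$, the boundary is $\{v\in\mathcal K:\mathsf d(0,v)=n\}$.
* If $a=2$, the boundary is $\{v\in\mathcal K:|v|\ge n\}$.

Let $A_n$ be the event that the boundary is nonempty. Its probability is of order $n^{-a}$ [KN1, KN2]. On $A_n$, the harmonic measure $\mu_n$ is the law of the first boundary point visited by simple random walk on $\mathcal K$ started from $0$. Its support has at least of order $n^a$ points (see Section 4). We write $\mathbb P_{\rm IIC}$ for the law of the incipient infinite cluster, that is, any weak limit point of $\mathbb P(\,\cdot\mid0\leftrightarrow w)$ as $|w|\to\infty$ [HJ].

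**Theorem 1.** *Let $a\in\{1,2\}$. There is a constant $\beta_a\in(0,a)$, depending neither on $d$ nor on $L$, with the following property. Given $\delta>0$, set*
$$\Delta_n=\mu_n\big(\{v:\mu_n(v)\notin[n^{-\beta_a-\delta},n^{-\beta_a+\delta}]\}\big).$$
*Then, for some $c>0$ and all large $n$,*
$$\mathbb E[\Delta_n\mid A_n]\le n^{-c}\qquad\text{and}\qquad\mathbb E_{\rm IIC}[\Delta_n]\le n^{-c}.$$
*The constant $\beta_1$ is the constant $\beta$ of Curien and Le Gall.*

In particular, with probability tending to one, some set of at most $n^{\beta_a+\delta}$ vertices has harmonic measure $1-o(1)$, while all sets of at most $n^{\beta_a-2\delta}$ vertices have harmonic measure $o(1)$.

The exponents come from a continuous model. Give each point of the Brownian tree a *depth*, equal to one minus its height if $a=1$, and to one minus its Brownian label if $a=2$. Condition the tree to reach negative depths. Brownian motion on the tree, run from the root until it reaches depth zero, selects a branch. Let $u_k$ be the first point of depth $e^{-k}$ on this branch. For a point $u$, let $\mu(u)$ be the probability, given the tree, that the selected branch contains $u$.

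**Theorem 2.** *With the constant $\beta_a$ of Theorem 1, we have $k^{-1}\log\mu(u_k)\to-\beta_a$ almost surely.*

For $a=1$ this is contained in [CLG]. The case $a=2$ is the new one.

Blanc-Renaudie and Hutchcroft [BH] recently proved that $\mathcal K$, with its chemical and resistance metrics, converges to the Brownian tree (see also [CCHS]). This is our main input, together with the half-space estimate of Panis and Schapira [PS]. A scaling limit does not by itself give Theorem 1. It describes a bounded number of scales, while the mass of one vertex is a product over about $\log n$ scales. Moreover, the walk selects a polynomially small fraction of the cluster, and the part of the cluster seen at a fine scale has to avoid all the rest.

We get around these difficulties by proving upper bounds only. Cutting the cluster at pivotal edges bounds $\mu_n(v)$ by a product of hitting probabilities, one for each scale. Each cut loses a constant factor, but this constant does not depend on the ratio $e^k$ between successive scales. We then estimate the moments of order $1\pm\theta/k$ of the harmonic measure. For large $\theta$ the gain at each scale exceeds the loss, and the two signs give the two bounds in Theorem 1.

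Section 2 deals with the continuous model and proves Theorem 2. The study of the subtree selected by harmonic measure and of its invariant law follows the ideas of [LPP, CLG, Li1], although here the invariant law is not explicit. Section 3 proves Theorem 1. Taking a supremum over obstacles, and restricting to clusters of four-dimensional growth, are ideas of Kozma and Nachmias [KN1, KN2]. Section 4 contains comments and questions.

## 2 The continuous setting

### 2.1 The Brownian tree and its spine

Let $(\mathcal T,\mathbf d,o,\nu)$ be the Brownian tree with its root and mass measure, under the Itô measure for which the height exceeds $t$ with measure $1/(2t)$. Let $(\xi_v)$ be its standard Brownian labels, with $\xi_o=0$ (see [LG, DLG]). The tree is compact, $o$ is a leaf, $\nu$ has full support and the labels are continuous. Given $r$, set
$$\rho(v)=r-\mathbf d(o,v)\quad(a=1),\qquad\rho(v)=r-\xi_v\quad(a=2),$$
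and write $\mathbf N_r$ for the measure governing $(\mathcal T,\rho)$.

*Rescaling by $\lambda$* multiplies depths by $\lambda$, distances by $\lambda^a$ and masses by $\lambda^{2a}$. It sends $\mathbf N_r$ to $\lambda^a\mathbf N_{\lambda r}$. Let $\mathcal Z=\{\rho<0\}$. For $r>0$, the quantity $\mathbf N_r(\mathcal Z\ne\emptyset)$ is a finite positive multiple of $r^{-a}$. We put $\Pi=\mathbf N_1(\,\cdot\mid\mathcal Z\neq\emptyset)$.

Finitely many points of $\mathcal T$ span a finite electrical network, in which resistance is length. The conductance $\mathcal C(\mathcal T)$ is the supremum, over finite $Z\subset\mathcal Z$, of the conductance between $o$ and $Z$. We let $\psi_{\mathcal T}(v)$ be the infimum, over finite $Z\subset\mathcal Z\setminus\{v\}$, of the probability that Brownian motion from $o$ reaches $v$ before $Z$. The series and parallel laws pass to these monotone limits.

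The *past* of $v$ consists of the segment $[o,v]$, its depth function, and the subtrees grafted on $[o,v)$. Under a probability $\mathbf P$, let $\rho_t=1-t$ if $a=1$, and let $(\rho_t)$ be a Brownian motion started from $1$ if $a=2$. Given this path, graft trees $\mathcal T_i$ at times $t_i$ according to a Poisson measure of intensity $4\,dt\,\mathbf N_{\rho_t}$. The spine decomposition [LG, DLG] states that
$$\mathbf N_1\Big[\int\nu(dv)\,G(\text{past of }v)\Big]=\int_0^\infty\mathbf E\big[G(\text{past of }t)\big]\,dt.\tag{1}$$

Let $T_k$ be the first time at which $\rho_t=e^{-k}$. Each $\mathcal T_i$ acts as a leak of conductance $\mathcal C(\mathcal T_i)$, and only finitely many leaks before $T_k$ are nonzero. The $k$-th *block* is the path on $[T_{k-1},T_k]$ with its leaks, rescaled by $e^{k-1}$. Under $\mathbf P$ the blocks are i.i.d., and their durations $\sigma_k$ satisfy $\mathbf E[1/\sigma_k]<\infty$.

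Let $\phi$ solve $\phi''=\phi\sum_i\mathcal C(\mathcal T_i)\delta_{t_i}$ with $\phi(0)=1$ and $\phi'(0)=0$. Set
$$\psi_k=\frac1{\phi(T_k)},\qquad Y_k=e^{-ak}\,\frac{\phi'(T_k)}{\phi(T_k)}.$$
Thus $\psi_k$ is the probability of reaching $T_k$ before being absorbed by a leak, and $Y_k$ is the rescaled conductance of the past, seen from $T_k$.

### 2.2 The subtree selected by the harmonic measure

Let $\mathcal U_k$ be the set of points $u$ that are the first point of depth $e^{-k}$ on their ancestral line and have a descendant in $\mathcal Z$. This set is finite, by uniform continuity of $\rho$. Let $\mathcal T^u$ be the tree of descendants of $u$, rescaled by $e^k$. Then
$$\Pi\Big[\sum_{u\in\mathcal U_k}G(\text{past of }u,\mathcal T^u)\Big]=e^{ak}\,\mathbf E\Big[\int\Pi(d\mathcal T')\,G(\text{past of }T_k,\mathcal T')\Big].\tag{2}$$
To see this, spread each term of the sum uniformly over the descendants of $u$, with respect to $\nu$. Apply (1), use the strong Markov property at $T_k$, and apply (1) backwards to the part after $T_k$. The factor $e^{ak}$ comes from scaling. Since $\mathcal C(\mathcal T)\le\sum_{u\in\mathcal U_1}1/\mathbf d(o,u)$, formula (2) gives $\Pi[\mathcal C]<\infty$.

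Let $\psi(u)$ and $Y(u)$ be defined from the past of $u\in\mathcal U_k$ as above. The proportion of the current from $o$ to $\mathcal Z$ that passes through $u$ is
$$\mu(u)=\psi(u)\,\frac{\mathcal C(\mathcal T^u)}{\mathcal C(\mathcal T^u)+Y(u)}.\tag{3}$$
These probabilities are consistent in $k$, and define a random ray $(u_k)$. They have the flow property: given $u_k=u$, the rest of the ray is chosen in the same way in $\mathcal T^u$. Let $\mathbf Q$ be the joint law of the tree, chosen according to $\Pi$, and its ray. The shift $S$ replaces this pair by $\mathcal T^{u_1}$ and the remaining part of the ray. Blocks, $\psi_k$ and $Y_k$ are defined under $\mathbf Q$ along the ray. We put
$$f(y)=\Pi\Big[\frac{\mathcal C}{\mathcal C+y}\Big],\qquad g_y(c)=\frac c{(c+y)f(y)},\qquad M_k=e^{ak}\psi_kf(Y_k).$$

**Lemma 3.** *Under $\mathbf Q$, the first $k$ blocks have density $M_k$ with respect to $\mathbf P$. Given these blocks, the image of the pair under $S^k$ has law $g_{Y_k}(\mathcal C)\cdot\mathbf Q$. For some constant $K$,*
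$$K^{-1}\min(1,c)\le g_y(c)\le K\max(1,c).\tag{4}$$
*Finally, there is a function $D_k$ of the $k$-th block, the same function for all $k$, such that $C_0:=\mathbf E[D_k]<\infty$, $\mathbf P(D_k\le1/2)>0$, and*
$$M_k\le e^{ak}\psi_k\le D_kM_{k-1}.\tag{5}$$

*Proof.* The first two assertions follow from (2), (3) and the flow property. Since $\min(1,c)\le c(1+y)/(c+y)\le\max(1,c)$, we have $K^{-1}\le(1+y)f(y)\le K$ for some $K$, and (4) follows.

Let $\lambda_k$ be the total conductance of the leaks in the middle third of the $k$-th block. The equation for $\phi$ gives
$$\psi_{k-1}/\psi_k\ge(1+Y_{k-1}\sigma_k/3)(1+\lambda_k\sigma_k/3).$$
Hence (5) holds with $D_k=Ke^a(1+3/\sigma_k)/(1+\lambda_k\sigma_k/3)$. This variable is integrable. It takes arbitrarily small values because, given the path, $\lambda_k$ is a nontrivial compound Poisson variable. $\square$

### 2.3 Proof of Theorem 2

By (4), the densities with respect to $\mathbf Q$ of the measures $j^{-1}\sum_{k<j}S^k_*\mathbf Q$ lie between two fixed positive integrable functions. A weak limit point in $L^1(\mathbf Q)$ defines an $S$-invariant probability $\overline{\mathbf Q}$ equivalent to $\mathbf Q$. Since $\phi'\ge0$, we have $\psi_{k+l}\le\psi_k\cdot(\psi_l\circ S^k)$. By Kingman's theorem, $k^{-1}\log\psi_k$ converges almost surely to an $S$-invariant limit.

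Let $E$ be an invariant event determined by the sequence of blocks. By Lemma 3, its conditional probability given the first $k$ blocks is at least $K^{-1}\mathbf Q[\min(1,\mathcal C);E]$. Lévy's zero-one law shows that $\mathbf Q(E)\in\{0,1\}$. The limit is therefore a constant, which we call $-\beta_a$. It is negative, because Kingman's theorem bounds it by $\overline{\mathbf Q}[\log\psi_1]<0$.

We next prove that $\beta_a<a$. Under $\mathbf P$, and given the first $k-1$ blocks, the ratio $X=M_k/M_{k-1}$ has mean one. By (5), it is at most $1/2$ with probability bounded below. The conditional mean of $\sqrt X$ equals that of $1-\frac12(1-\sqrt X)^2$, so it is at most $e^{-c}$ for some $c>0$. Consequently
$$\mathbf Q(M_k\le e^{ck})\le e^{ck/2}\,\mathbf E[\sqrt{M_k}]\le e^{-ck/2}.$$
As $\psi_k\ge e^{-ak}M_k$, we obtain $\beta_a\le a-c$.

Finally, $\mu(u_k)\le\psi_k$, while (2) and (5) give
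$$\mathbf Q[\psi_k/\mu(u_k)]=e^{ak}\mathbf E[\psi_k]\le C_0.\tag{6}$$
By the Borel-Cantelli lemma, $k^{-1}\log\mu(u_k)\to-\beta_a$ almost surely. $\square$

If $a=1$, the ancestors of $\mathcal Z$ of height at most one form the continuous reduced tree of [CLG], and $\mu(u_k)$ is the harmonic measure of a ball of radius $2e^{-k}$ around the exit point. Hence $\beta_1=\beta$ (see also [Li1, Theorem 2] with $\alpha=2$).

### 2.4 Two estimates along the spine

**Proposition 4.** *For every real $\theta$,*
$$\limsup_{k\to\infty}\,e^{ak}\,\mathbf E\big[\psi_k^{1+\theta/k}\big]\le C_0\,e^{-\theta\beta_a}.$$

*Proof.* By (6), the measure $e^{ak}\psi_k\cdot\mathbf P$ has mass at most $C_0$. Fix $\varepsilon>0$. By (5), the mass it gives to $\{|k^{-1}\log\psi_{k-1}+\beta_a|>\varepsilon\}$ is at most $C_0$ times the $\mathbf Q$-probability of this event, which tends to zero. By (6) applied to $k-1$, the mass it gives to $\{\psi_k\le e^{-\varepsilon k}\psi_{k-1}\}$ is at most $C_0e^{a-\varepsilon k}$. Outside these two events, $|k^{-1}\log\psi_k+\beta_a|\le2\varepsilon$.

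The factor $\psi_k^{\theta/k}$ is bounded on $\{\psi_k\ge e^{-2ak}\}$, uniformly in $k$. The complement of this event contributes at most $e^{ak-2a(k+\theta)}$ to the quantity in the statement. The result follows. $\square$

Let $\mathcal W_\varepsilon$ be the set of $v\in\mathcal T$ such that $[o,v]$ contains a point of depth at most $e^{-k}$, but no point of depth less than $e^{-k}$ at distance more than $\varepsilon$ from $v$. On the spine, this means $T_k\le t\le T_k+\varepsilon$ almost surely. For such $t$, the probability of reaching $t$ is at most $\psi_k$. So (1) gives, for $s>0$,
$$\mathbf N_1\Big[\int_{\mathcal W_\varepsilon}\psi_{\mathcal T}(v)^s\,\nu(dv)\Big]\le\varepsilon\,\mathbf E[\psi_k^s].\tag{7}$$

## 3 The discrete setting

### 3.1 Critical percolation clusters

We write $\langle u\rangle=\max(1,|u|)$, $\Lambda_j(v)=\{u:|u-v|\le j\}$, and $B(x,r)$ for the chemical ball. Constants implicit in $\lesssim$ depend only on $d$ and $L$. Probabilities of edge-disjoint connections are bounded by the BK inequality without further mention. We use the following known results.

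**(P1)** [HHS, Ha] The two-point function satisfies $\tau(u,v)\asymp\langle u-v\rangle^{2-d}$. Since $d\ge7$, summation gives, for $D\ge0$,
$$\sum_{y:|y-v|\ge D}\tau(v,y)\tau(y,b)\lesssim\max(D,\langle b-v\rangle)^{4-d},\qquad\sum_{v,y:|v|\ge D}\tau(0,v)\tau(v,y)\tau(y,0)\lesssim\frac1{1+D}.\tag{8}$$

**(P2)** [KN1] We have $\mathbb E|B(0,r)|\lesssim r$. The probability of reaching chemical distance $r$ is of order $1/r$, and the upper bound holds on every subgraph of the lattice. The tree-graph bound [AN] then gives $\mathbb E|B(0,r)|^2\lesssim r^3$.

**(P3)** [KN2, Ai] We have $\mathbb P(\mathcal K\not\subset\Lambda_r(0))\asymp r^{-2}$ and $\mathbb P(|\mathcal K\cap\Lambda_j(v)|\ge\lambda j^4)\lesssim j^de^{-c\lambda}$.

**(P4)** [PS] Let $\mathbb H$ be a coordinate half-space and let $\delta(u)\ge1$ be the distance from $u\in\mathbb H$ to its complement. The probability of a connection within $\mathbb H$ satisfies
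$$\tau_{\mathbb H}(u,v)\lesssim\min(\delta(u),\langle u-v\rangle)\,\min(\delta(v),\langle u-v\rangle)\,\langle u-v\rangle^{-d}.$$

Let $\partial\mathbb H=\{\delta\le L\}$, and let $X_R$ count the $v\in\partial\mathbb H\cap\Lambda_R(x)$ connected to $x$ within $\mathbb H$. Then (P4) implies
$$\sum_{v:\delta(v)=j}\tau_{\mathbb H}(x,v)\lesssim j,\qquad\sum_{v\in\partial\mathbb H\setminus\Lambda_R(x)}\tau_{\mathbb H}(x,v)\lesssim\frac{\delta(x)}R,\qquad\mathbb E[X_R^2]\lesssim R^2.\tag{9}$$
The first two bounds follow by summation. For the third, use $\mathbb E[X_R^2]\le\sum_b\tau(x,b)\big(\sum_v\tau_{\mathbb H}(b,v)\big)^2$, where $v$ ranges over $\partial\mathbb H\cap\Lambda_R(x)$. The inner sum is $\lesssim1$, and it is $\lesssim(R/|b-x|)^{d-1}$ when $|b-x|\ge2R$.

To state the scaling limit, let $\mathsf d_{\rm piv}(u,v)$ be the number of open pivotal edges between $u$ and $v$, and let $\mathsf R$ be the effective resistance. For the cluster $\mathcal K$ of a root $x$ and a large integer $r$, put
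$$m=r^a,\qquad\rho^0(v)=r-\mathsf d(x,v)\quad(a=1),\qquad\rho^0(v)=r-(v-x)_1\quad(a=2).$$

**(P5)** [BH] There are constants $\kappa_0,\dots,\kappa_4>0$ such that, for each $\eta>0$, the law of
$$\Big(\mathcal K,\frac{\mathsf d}{\kappa_1m},\frac{\mathsf d_{\rm piv}}{\kappa_2m},\frac{\mathsf R}{\kappa_3m},\frac{\text{counting measure}}{\kappa_4m^2},\frac{\rho^0}r,x\Big)$$
under $\kappa_0m\mathbb P$, restricted to total mass at least $\eta$, converges as $r\to\infty$. The limit is the law of $(\mathcal T,\mathbf d,\mathbf d,\mathbf d,\nu,\rho,o)$ under $\mathbf N_1$, with the same restriction. The topology is the rooted Gromov-Hausdorff-Prokhorov-function topology.

We have used scaling to normalize the depth. The convergence of the three metrics is uniform; since $\mathsf d_{\rm piv}\le\mathsf R\le\mathsf d$, this already follows from uniformity for $\mathsf d$ and convergence at sampled points.

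Call $\mathcal K$ *large* if $\rho^0\le r/2$ somewhere on it. This event has probability $\lesssim1/m$.

**(P6)** We have $\lim_{\eta\to0}\limsup_{r\to\infty}m\,\mathbb P(\mathcal K\text{ is large},\ |\mathcal K|\le\eta m^2)=0$.

For $a=2$, this follows from the lower tail bound for the volume in [CHS]. For $a=1$, some generation between $r/6$ and $r/3$ has $\lesssim\eta r$ vertices. Applying (P2) before and after the first such generation bounds the probability by a multiple of $\eta/r$.

### 3.2 The flow property of discrete harmonic measure

In a finite connected graph with root $x$, a *bridge* is an edge whose removal disconnects the graph. We orient it away from $x$, from its tail to its head. The components left after deleting all bridges are the *sausages*. Two vertices of the same sausage are joined by two edge-disjoint paths.

The *way* to a vertex $v$ is the string of bridges and sausages that every self-avoiding path from $x$ to $v$ traverses. The *ends* of these sausages are the tails of the bridges and $v$ itself.

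Fix a root $x$, an integer $r\ge1$ and a finite set $F\not\ni x$, called the obstacle. Let $\mathsf d_F$ be the chemical distance after deleting $F$. Define the depth by
$$\rho(v)=r-\mathsf d_F(x,v)\quad(a=1),\qquad\rho(v)=r-(v-x)_1\quad(a=2).$$
Let $I$ be the set of vertices reached from $x$ by an open path that avoids $F$ and on which $\rho>0$. An *exit* is an open edge from $I$ to a vertex outside $I\cup F$. The *exploration* $H=H(x,r,F)$ is the open subgraph induced on $I$, together with its exits. Bridges and sausages of $H$ refer to the induced subgraph.

For simple random walk on $H$ started from $x$, let $\mu_H$ be the law of the first exit used, with $\mu_H=0$ if there is no exit. Let $\psi_H(y)$ be the probability of visiting $y$ before using an exit.

A bridge $(y,x')$ splits $H$ into a part $H_-$ containing $x$ and a part $H_+$ rooted at $x'$. Their vertex sets are denoted by $I_-$ and $I_+$.

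**Lemma 5.** (i) *If $z$ is an exit of $H_+$ and $v\in I_+$, then*
$$\mu_H(z)\le\psi_{H_-}(y)\,\mu_{H_+}(z),\qquad\psi_H(v)\le\psi_{H_-}(y).$$

(ii) *For every nonnegative function $G$,*
$$\mathbb E\sum_{\text{bridges }(y,x')}G(H_-,y,H_+)\le\frac{p_c}{1-p_c}\,\mathbb E\sum_{y\in I}\sum_{x'}\mathbb E'\big[G(H,y,H')\big].$$
*On the right, $x'$ ranges over the neighbours of $y$ outside $I\cup F$ with $r'\ge1$, where $r'=\rho(y)-1$ if $a=1$ and $r'=\rho(x')$ if $a=2$. The expectation $\mathbb E'$ is over $H'=H(x',r',F\cup I)$ in an independent configuration.*

*Proof.* To enter $H_+$, the walk must first visit $y$. Given that it exits from $H_+$, decompose it at its last visit to $x'$. This shows that the exit has law $\mu_{H_+}$, and proves (i).

For (ii), observe that closing the bridge turns the exploration into $H_-$, and that $H_+=H(x',r',F\cup I_-)$. When $a=1$, both facts hold because geodesics to $I_-$ stay in $I_-$, and geodesics to $I_+$ cross the bridge and then stay in $I_+$. The event that the exploration equals a given graph depends only on edges touching its vertex set $I_-$. The second exploration uses none of these edges. Closing the bridge accounts for the factor $p_c/(1-p_c)$. $\square$

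### 3.3 Choosing the bridges

Until the end of Section 3.5, we fix an integer $k\ge2$, take $r$ large, and put $h=\lfloor e^{-k}r/5\rfloor$. We define weights $w(y)=w_H(y)$ that select bridges of depth close to $h$. The same definitions, with the same $h$, are used for explorations started at a depth other than $r$.

*If $a=1$*, let $b(y)$ be the vertex of the sausage of $y$ closest to the root, and set
$$w(y)=h^{-1}\,\#\{j\in\mathbb Z:h<j\le2h,\ \rho(y)\le j\le\rho(b(y))\}.$$
If $w(y)>0$, we say that $y$ is its own *anchor*.

*If $a=2$*, let $\mathbb H=\{\rho>h-L\}$. A vertex $v\in\partial\mathbb H$ is an *anchor* of $y$ if, for some $b$, the graph $H$ contains four edge-disjoint paths
$$x\to b,\qquad b\to v,\qquad v\to y,\qquad y\to b,$$
of which the first two lie in $\mathbb H$. Trivial paths are allowed. We set $w(y)=1$ if $y$ has an anchor, and $w(y)=0$ otherwise.

In both cases an anchor of $y$ belongs to the sausage of $y$ and has depth at most $2h$. For a bridge $(y,x')$, the definitions give
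$$w_H(y)=w_{H_-}(y),\qquad w_H\le w_{H_+}\ \text{ on }I_+.\tag{10}$$

By the way to an exit we mean the way to its endpoint in $I$. In $H(x,r,F)$, *the ends on the way to any exit have total weight at least one*. If $a=1$, this holds because the intervals $[\rho(y),\rho(b(y))]$ partition $\{1,\dots,r\}$. If $a=2$, choose two edge-disjoint crossings of each sausage and follow the first ones. The first vertex of depth at most $h$ is then an anchor of the end of its sausage.

Call $H$ *bad* if some end $y$ on the way to an exit has $w(y)>0$ and $\rho(y)\notin[h/2,2h]$. Set $c_*=1/(2d)$.

**Lemma 6.** *The following bounds hold for every obstacle.*

(i) *If the starting depth is at most $6h$, then $\mathbb E\sum_yw(y)\lesssim1$.*

(ii) *If the starting depth is $r$, and $r$ is large, then $\mathbb P(H\text{ is bad})\le\frac12r^{-a-c_*}$.*

*Proof for $a=1$.* Put $\ell(y)=1+\rho(b(y))-\rho(y)$, so that $w(y)\le\ell(y)/h$. There are two edge-disjoint self-avoiding paths from $b=b(y)$ to $y$, each with at least $\ell(y)$ vertices. They are edge-disjoint from a geodesic from $x$ to $b$.

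If $\ell(y)\ge D$ and $D$ is large, at least half of the vertices $v$ of the first path satisfy $|v-b|\ge cD^{1/d}$. Summing over $b$, $v$ and $y$, and using (P2) and (8), we get for starting depth $r'$
$$\mathbb E\sum_y\ell(y)\mathbf 1_{\{\ell(y)\ge D\}}\lesssim r'D^{-1/d}.\tag{11}$$
For bounded $D\ge1$ the same bound follows by counting all the vertices $v$. Taking $D=1$ gives (i).

If $H$ is bad, then $\ell(y)\ge h/2$ for some $y$. Choose $v$ on the first path with $|v-b|\ge ch^{1/d}$, and $v'$ on the second path. There are at least $h^2/8$ such pairs. Each yields edge-disjoint connections $b\to v\to v'\to b$. By Markov's inequality and (8), the probability is $\lesssim rh^{-2-1/d}$, which proves (ii).

*Proof for $a=2$.* Sum first over $y$, then over $v$, and then over $b$ according to $j=\delta(b)$. By (8) and (9),
$$\mathbb E\,\#\{y:y\text{ has an anchor }v\text{ with }|y-v|\ge D\}\lesssim\sum_{j\ge1}j\max(j,D)^{4-d}\lesssim\frac1{1+D}.\tag{12}$$
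Taking $D=0$ gives (i).

An end $y$ on the way to an exit has a further edge-disjoint connection to $\{\rho\le0\}$. By (P3), this costs a factor $\lesssim\rho(y)^{-2}$. By (12) with $D=h$, the ends with $\rho(y)>2h$ contribute $\lesssim h^{-3}$ to the probability in (ii).

If $\rho(y)<h/2$, then $\tau(y,b)\lesssim(h+j)^{2-d}$. The path from $v$ to $y$ lies in $\{\rho>0\}$, so by (9) its probability, multiplied by $\rho(y)^{-2}$ and summed over these $y$, is $\lesssim\log h$. These ends therefore contribute
$$\lesssim\sum_jj(h+j)^{2-d}\log h\lesssim h^{-3}\log h.\qquad\square$$

### 3.4 Removing the obstacle

Call $F$ *$r$-sparse* if $|F\cap\Lambda_j(v)|\le(\log r)^3j^4$ for all $v$ and all $j\ge1$. In Sections 3.4 and 3.5, the starting depth is $r$ and all limits as $r\to\infty$ are uniform over $r$-sparse obstacles. We compare $H$ with the full cluster $\mathcal K$ of $x$, in which $F$ is not deleted.

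Say that $y$ is *spoilt* if two conditions hold:

* it is joined to $x$ by a self-avoiding open path of length more than $\sqrt m$;
* it is joined to some $u\in F$ by two edge-disjoint open paths, the case $u=y$ being allowed.

This event is increasing. A vertex $v\in\mathcal K$ is *clean* if no end on its way in $\mathcal K$ is spoilt.

Suppose that $v\in I$ is clean, and let $\gamma$ be a self-avoiding path from $x$ to $v$ avoiding $F$. Then $\gamma$ leaves the last sausage meeting $F$, if there is one, or terminates in it, within $\sqrt m$ steps. Hence
$$\mathsf d(x,u)\le\mathsf d_F(x,u)\le\mathsf d(x,u)+\sqrt m\qquad(u\in\gamma).\tag{13}$$
If $\gamma$ is a geodesic for $\mathsf d_F$, its part after the first $\sqrt m$ steps is a geodesic of $\mathcal K$.

**Lemma 7.** *For each fixed $M$, the expected number of vertices of $B(x,Mm)$ that are not clean is $o(m)$. If $a=2$, the expected number of vertices of $\partial\mathbb H$ that are connected to $x$ within $\mathbb H$ and are not clean is $o(1)$.*

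*Proof.* If an end $y$ on the way to $v$ is spoilt, this is witnessed by edges of the way to $y$. A self-avoiding path from $x$ to $v$ passes through $y$ and uses none of these edges afterwards. By (P2) and (9), it is thus enough to show that $\sum_y\mathbb P(y\text{ is spoilt})\to0$.

Put $D=(\log r)^4$ and $D'=m^{1/10}$. There are three cases.

Suppose first that $|u-x|>D$. Let $b$ be the first vertex at which a path from $x$ meets the two paths between $u$ and $y$. The contribution is at most
$$\sum_{u\in F\setminus\Lambda_D(x)}\sum_{b,y}\tau(x,b)\tau(b,u)\tau(u,y)\tau(y,b)\lesssim\sum_{u\in F\setminus\Lambda_D(x)}\langle u-x\rangle^{2-d}\lesssim(\log r)^3D^{6-d}.$$
Here we used (8), the inequality $2d-6>d$, and sparseness.

If $|u-x|\le D$ and $|y-x|>D'$, the contribution is at most $\sum_{u,y}\tau(u,y)^2\lesssim D^d(D')^{4-d}$.

If $|y-x|\le D'$, count the vertices $v$ of the long path from $x$ to $y$. The contribution is at most $m^{-1/2}\sum_{v,y}\tau(x,v)\tau(v,y)\lesssim m^{-1/2}(D')^4$.

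All three bounds tend to zero. $\square$

**Lemma 8.** *The expected total weight of the vertices with no clean anchor tends to zero. Moreover, for every $\eta>0$ there is $C_{\eta,k}$ such that, for large $r$ and every event $E$,*
$$\mathbb E\Big[\sum_yw(y);E\Big]\le\eta+C_{\eta,k}\sqrt{m\,\mathbb P(E)}.$$

*Proof.* If $a=1$, by (11) we may discard the vertices with $\ell(y)\ge D$, at an arbitrarily small cost in expectation. The other vertices have weight at most $D/h$ and lie in $B(x,r)$. The first assertion follows from Lemma 7. The second follows from the Cauchy-Schwarz inequality and $\mathbb E|B(x,r)|^2\lesssim r^3$.

If $a=2$, by (12) we may discard the vertices having an anchor at distance at least $D$. Each $v$ is an anchor of at most $(2D+1)^d$ remaining vertices, so Lemma 7 gives the first assertion. By (9), we may also discard the anchors outside $\Lambda_{Mr}(x)$, for large $M$. The remaining weight is at most $(2D+1)^dX_{Mr}$, and $\mathbb E[X_{Mr}^2]\lesssim M^2m$. $\square$

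### 3.5 Comparison with the continuous model

The essential point of the next result is that its constant does not depend on $k$.

**Proposition 9.** *There is a constant $C_1$, depending only on $d$ and $L$, such that for all $k\ge2$ and $s>0$,*
$$\limsup_{r\to\infty}\ \sup_{F\ r\text{-sparse}}\ \mathbb E\sum_{y\in I}w(y)\psi_H(y)^s\le C_1\,\mathbf E[\psi_k^s].$$

*Proof.* Let $0<\varepsilon<e^{-k}/6$. Define $W_\varepsilon(H)$ as the set of $y\in I$ joined to $x$ by a self-avoiding path of $H$ that has length at most $m/\varepsilon$ and first visits $\{\rho\le e^{-k}r\}$ during its last $\varepsilon m$ steps.

**First step: from weights to volume.** Put $\kappa=\kappa_2/\kappa_1$. Call $\mathcal K$ *regular* if:

* its chemical diameter is at most $m/(2\varepsilon)$;
* $|\rho^0(u)-\rho^0(v)|\le h/2$ whenever $\mathsf d(u,v)\le\varepsilon m$;
* $|\mathsf d_{\rm piv}-\kappa\mathsf d|\le\kappa\varepsilon m/4$ for all pairs of vertices.

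By (P5) and (P6),
$$\lim_{\varepsilon\to0}\limsup_{r\to\infty}\,m\,\mathbb P(\mathcal K\text{ is large and not regular})=0.$$
If there is a clean anchor, then $\mathcal K$ is large, by (13). Lemma 8 therefore allows us to assume that $\mathcal K$ is regular and that $y$ has a clean anchor $v$. The error vanishes when $r\to\infty$ and then $\varepsilon\to0$.

Let $\gamma$ be a $\mathsf d_F$-geodesic from $x$ to $v$. By (13), its length is at most $m/\varepsilon$. It lies in $H$, which is clear if $a=1$. If $a=2$, each sausage of $\mathcal K$ on the way to $v$ meets $\mathbb H$. By regularity, $\rho$ varies by at most $h/2$ on it, so it lies in $\{\rho>0\}$.

Consider the first visit of $\gamma$ to $\{\rho\le e^{-k}r\}$. It occurs after more than $\sqrt m$ steps, and more than $\varepsilon m$ steps before $v$. This is immediate if $a=1$, and follows from regularity if $a=2$. The next $\lfloor\varepsilon m\rfloor$ steps thus form a geodesic of $\mathcal K$, and contain at least $\kappa\varepsilon m/2$ bridges $(y',x')$ of $\mathcal K$. Each of these is a bridge of $H$ on the way to $y$, and satisfies $y'\in W_\varepsilon(H_-)$ and $\rho(x')\le6h$.

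By Lemma 5(i) and (10), the retained part of $\sum_yw(y)\psi_H(y)^s$ is at most
$$\frac2{\kappa\varepsilon m}\sum_{\text{bridges }(y',x')}\mathbf 1_{\{y'\in W_\varepsilon(H_-),\ \rho(x')\le6h\}}\,\psi_{H_-}(y')^s\sum_{y\in I_+}w_{H_+}(y).$$
By Lemmas 5(ii) and 6(i), its expectation is
$$\lesssim\frac1{\varepsilon m}\,\mathbb E\sum_{y\in W_\varepsilon(H)}\psi_H(y)^s.\tag{14}$$

**Second step: passage to the limit.** We claim that
$$\limsup_{r\to\infty}\frac1m\,\mathbb E\sum_{y\in W_\varepsilon(H)}\psi_H(y)^s\le\frac{\kappa_4}{\kappa_0}\,\mathbf N_1\Big[\int_{\mathcal W_{\varepsilon/\kappa_1}}\psi_{\mathcal T}(v)^s\,\nu(dv)\Big].\tag{15}$$
Together with (7) and (14), this proves the proposition.

Fix a sequence of radii and sparse obstacles realizing the upper limit. By Lemma 7, we may restrict the sum to clean vertices, and then $\mathcal K$ is large whenever the sum is nonzero. Large clusters with $|\mathcal K|\le\eta m^2$ contribute $\lesssim\eta$ to the left side of (15). So we may condition on $|\mathcal K|\ge\eta m^2$. Under this conditioning the sum divided by $m^2$ is bounded in $L^2$, since $W_\varepsilon(H)\subset B(x,m/\varepsilon)$.

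By Skorokhod's theorem, assume that the convergence in (P5) is almost sure, with all spaces embedded in a common compact metric space. By Lemma 7, after passing to a subsequence, we may also assume that the rescaled mass of the vertices that are not clean tends to zero. Since $\nu$ has full support, every point of $\mathcal T$ is then a limit of clean vertices.

By Fatou's lemma, it suffices to prove the following. If clean vertices $y_r\in W_\varepsilon(H)$ converge along a subsequence to $v\in\mathcal T$, then
$$v\in\mathcal W_{\varepsilon/\kappa_1}\qquad\text{and}\qquad\limsup\psi_H(y_r)\le\psi_{\mathcal T}(v).$$

Every vertex $u$ of a self-avoiding path from $x$ to $y_r$ satisfies $\mathsf d_{\rm piv}(x,u)+\mathsf d_{\rm piv}(u,y_r)=\mathsf d_{\rm piv}(x,y_r)$. The paths in the definition of $W_\varepsilon(H)$ therefore converge, as sets, to $[o,v]$. The rescaled depths along them converge too, by (13) when $a=1$. So $[o,v]$ reaches depth $e^{-k}$. If it had a point of depth less than $e^{-k}$ at distance more than $\varepsilon/\kappa_1$ from $v$, the paths would visit $\{\rho\le e^{-k}r\}$ before their last $\varepsilon m$ steps. Thus $v\in\mathcal W_{\varepsilon/\kappa_1}$.

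Now take a finite nonempty set $Z\subset\mathcal Z\setminus\{v\}$, and approximate its points by a set $Z_r$ of clean vertices. For large $r$, the set $Z_r$ is disjoint from $I$, because $\rho\le\rho^0$. Since $o$ is a leaf, the segments from $o$ to the points of $Z\cup\{v\}$ share an initial piece of positive length. By convergence of $\mathsf d_{\rm piv}$, the ways to $Z_r\cup\{y_r\}$ share at least $cm$ bridges for some random $c>0$. Let $x_*$ be the head of the last common bridge. Since these vertices are clean, the parts of their ways from $x_*$ onwards avoid $F$.

To reach $y_r$ before exiting, the walk on $H$ must go to $x_*$ and then reach $y_r$ before $Z_r$. The probability of the second event depends only on the ways from $x_*$ onwards, since everything else hangs from them by single bridges. It is thus unaffected by $F$. We conclude that $\psi_H(y_r)$ is at most the probability that the walk on $\mathcal K$, started from $x$, reaches $y_r$ before $Z_r$.

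The hitting distribution of a finite set not containing $x$ is proportional to $g^{-1}\mathbf 1$. Here $g$ is the restriction to that set of the Green kernel killed at $x$,
$$g(u,u')=\tfrac12\big(\mathsf R(x,u)+\mathsf R(x,u')-\mathsf R(u,u')\big).$$
By (P5), the rescaled matrices converge to the corresponding positive definite matrix in $\mathcal T$. So our upper bound converges to the probability of reaching $v$ before $Z$ in $\mathcal T$. Taking the infimum over $Z$ proves (15). $\square$

### 3.6 Proof of Theorem 1

Write $\beta=\beta_a$ and fix $\delta>0$. We will choose a real number $\theta$, and then a large integer $k$. Put
$$s=1+\theta/k>0,\qquad\Phi(u,t)=\min(u,u^st^{1-s}).$$
The function $\Phi$ is nondecreasing in $u$, and $\Phi(\psi u,t)=\psi\,\Phi(u,t/\psi)$.

Call a set *admissible* if it has at most $(\log n)^2j^4$ points in each $\Lambda_j(v)$, $j\ge1$. By (P3), the cluster of the origin is contained in $\Lambda_{n^2}(0)$ outside an event of probability $O(n^{-4})$. A union bound over $v$ and $j$, again using (P3), then gives
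$$\mathbb P(\mathcal K\text{ is not admissible})=O(n^{-4}).\tag{16}$$
For $1\le r\le n$ and $t>0$, define
$$U(r,t)=r^a\sup_{x,F}\,\mathbb E\Big[\sum_{\text{exits }z}\Phi(\mu_H(z),t)\,;\ F\cup I\text{ is admissible}\Big],\qquad H=H(x,r,F).$$

**First step: the recursion.** Let $\gamma\in(0,1)$ be a constant chosen below, and let $n^\gamma<r\le n$. For large $n$, admissible sets are $r$-sparse.

If $H$ is not bad, the way to each exit contains bridges $(y,x')$ with $\rho(x')\in[h/3,3h]$ whose tails have total weight at least one. By Lemma 5(i) and (10),
$$\sum_z\Phi(\mu_H(z),t)\le\mathbf 1_{\{H\text{ bad}\}}+\sum_{(y,x')}w_{H_-}(y)\,\psi_{H_-}(y)\sum_{z\text{ exit of }H_+}\Phi\Big(\mu_{H_+}(z),\frac t{\psi_{H_-}(y)}\Big),$$
where the sum is over bridges with $\rho(x')\in[h/3,3h]$. The admissibility condition for $H$ is the same as that for $H_+$ with obstacle $F\cup I_-$. Lemmas 5(ii) and 6(ii) therefore give
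$$U(r,t)\le\tfrac12r^{-c_*}+C_2e^{ak}\sup_F\mathbb E\sum_yw(y)\psi_H(y)\max_{r'}U\big(r',t/\psi_H(y)\big).\tag{17}$$
Here $F$ is $r$-sparse, $e^{-k}/20\le r'/r\le e^{-k}$, and $C_2$ depends only on $d$ and $L$.

By (6) and Propositions 4 and 9, there is $\Gamma>0$, independent of $\theta$ and $k$, such that
$$C_2e^{ak}\,\mathbb E\sum_yw(y)\psi_H(y)\le e^\Gamma,\qquad C_2e^{ak}\,\mathbb E\sum_yw(y)\psi_H(y)^s\le e^{\Gamma-\theta\beta}.\tag{18}$$
These bounds hold once $k$ is large in terms of $\theta$, and $r$ is large in terms of $\theta$ and $k$.

**Second step: solving the recursion.** Put
$$\alpha=\frac{\Gamma+1-\theta\beta}k,\qquad\gamma=\frac{\Gamma+2}{c_*k},$$
and take $k$ so large that $|\alpha|\le1/4$ and $\gamma<1$. We claim that, for a constant $C$, all large $n$, all $r\le n$ and all $t>0$,
$$U(r,t)\le Cn^{3\gamma}r^\alpha t^{1-s}+n^{-c_*\gamma}r^{(\Gamma+1)/k}.\tag{19}$$

By (P2) and (9), the expected number of exits is $\lesssim r$ if $a=1$, and $\lesssim1$ if $a=2$. Thus $U(r,t)\lesssim r^2t^{1-s}$, which proves (19) for $r\le n^\gamma$.

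For larger $r$ we use induction, and insert (19) into (17). We have $(r'/r)^\alpha\le20^{|\alpha|}e^{-k\alpha}\le e^{\theta\beta-\Gamma}$. By the second bound in (18), the first term of (19) is reproduced. By the first bound in (18), the second term is reproduced with a factor $e^{-1}$. This leaves room for $\frac12r^{-c_*}\le\frac12n^{-c_*\gamma}$, and (19) follows.

Take $r=n$. The second term of (19) equals $n^{-1/k}$. For $t=n^{-\beta+\delta\,\mathrm{sgn}\,\theta}$, the first term equals
$$C\,n^{(\Gamma'-|\theta|\delta)/k},\qquad\Gamma'=3(\Gamma+2)/c_*+\Gamma+1.$$
Choose $|\theta|=(\Gamma'+1)/\delta$. Using (16) and the empty obstacle, we obtain, for both signs of $\theta$,
$$\mathbb E\sum_z\Phi(\mu_H(z),t)=O(n^{-a-1/k}),\qquad H=H(0,n,\emptyset).\tag{20}$$

**Third step: conclusion.** If $a=1$, the measure $\mu_H$ is the law of the edge through which the walk first reaches the boundary. If $a=2$, a walk leaving the box through an edge $z$ also leaves, for the first time, one of the $2d$ half-spaces that define the box. The probability of $z$ for the box is thus at most its probability for one of these half-spaces. By symmetry and monotonicity of $\Phi$, (20) holds for the box as well.

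We have $\Phi(u,t)=u$ when $\theta>0$ and $u\ge t$, and also when $\theta<0$ and $u\le t$. So the exit edges whose probability lies outside $[n^{-\beta-\delta},n^{-\beta+\delta}]$ have expected total probability $O(n^{-a-1/k})$.

Each boundary vertex is the endpoint of a bounded number of exit edges. If its mass is less than $n^{-\beta-\delta}$, then so is the mass of each of these edges. If its mass exceeds $n^{-\beta+2\delta}$, then one of these edges carries a fixed fraction of it, and has mass more than $n^{-\beta+\delta}$. Since $\delta$ is arbitrary, we get $\mathbb E[\Delta_n;A_n]\le n^{-a-c}$ for some $c>0$. This is the first assertion of the theorem.

For the second, let $E$ be an event determined by the explored part of the ball and its exit edges. Then
$$\mathbb P_{\rm IIC}(E)\lesssim\sqrt{n^a\,\mathbb P(E)}.\tag{21}$$
For $a=1$ this is [KN1, Lemma 2.5]. For $a=2$, let $X$ be the number of exit edges. A connection to a distant point must start from one of them and use unexplored edges. By (P1),
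$$\mathbb P_{\rm IIC}(E)\lesssim\mathbb E[X;E].\tag{22}$$
By (9), applied to each face of the box, $\mathbb E[X^2]\lesssim n^2$, and (21) follows. Apply (21) to $E=A_n\cap\{\Delta_n>n^{-c/2}\}$, which has probability at most $n^{-a-c/2}$. We obtain $\mathbb E_{\rm IIC}[\Delta_n]\lesssim n^{-c/4}$, and the proof is complete. $\square$

## 4 Comments and questions

The inequality $\beta_a<a$ is a true dimension drop. Indeed, (22) holds for both values of $a$, and every exit edge has positive harmonic measure. Hence
$$\mathbb P_{\rm IIC}(X\le\varepsilon n^a)\lesssim\varepsilon n^a\,\mathbb P(A_n)\lesssim\varepsilon.$$
For the conditioned cluster, (P2) and (P3) give
$$\mathbb P(0<X\le\varepsilon n^a)\le\mathbb P(A_n\setminus A_{\lceil(1+\eta)n\rceil})+C\varepsilon\eta^{-a}n^{-a}.$$
Since $n^a\mathbb P(A_n)$ converges [BH], this is a small fraction of $\mathbb P(A_n)$ when $\eta$, and then $\varepsilon$, are small.

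The constant $\beta_1$ has an explicit expression in terms of the law of the conductance [CLG, Li1]. It comes from an explicit invariant measure, which we do not have when $a=2$.

**Question 1.** *Is there a similar formula for $\beta_2$, and what is its numerical value?*

We used the flat faces of the box only through (P4) and the comparison with finitely many half-spaces.

**Question 2.** *Does the exponent $\beta_2$ also govern the exit from a round ball?*

Finally, our treatment of obstacles relies on $d>6$, since a path in the cluster must be unlikely to meet a four-dimensional set.

**Question 3.** *Does the harmonic measure of critical percolation clusters have a universal exponent in each dimension $d\le6$?*

## References

[Ai] M. Aizenman, On the number of incipient spanning clusters. *Nuclear Phys. B* 485 (1997).

[AN] M. Aizenman and C. M. Newman, Tree graph inequalities and critical behavior in percolation models. *J. Stat. Phys.* 36 (1984).

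[BH] A. Blanc-Renaudie and T. Hutchcroft, Super-Brownian limits and the $k$-point function for high-dimensional percolation. arXiv:2607.22387.

[CCHS] S. Chatterjee, P. Chinmay, J. Hanson and P. Sosoe, Limiting distribution of the chemical distance in high dimensional critical percolation. arXiv:2509.06236.

[CHS] S. Chatterjee, J. Hanson and P. Sosoe, Subcritical connectivity and some exact tail exponents in high dimensional percolation. *Comm. Math. Phys.* 403 (2023).

[CLG] N. Curien and J.-F. Le Gall, The harmonic measure of balls in random trees. *Ann. Probab.* 45 (2017).

[DLG] T. Duquesne and J.-F. Le Gall, Probabilistic and fractal aspects of Lévy trees. *Probab. Theory Related Fields* 131 (2005).

[Ha] T. Hara, Decay of correlations in nearest-neighbor self-avoiding walk, percolation, lattice trees and animals. *Ann. Probab.* 36 (2008).

[HHS] T. Hara, R. van der Hofstad and G. Slade, Critical two-point functions and the lace expansion for spread-out high-dimensional percolation and related models. *Ann. Probab.* 31 (2003).

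[HJ] R. van der Hofstad and A. A. Járai, The incipient infinite cluster for high-dimensional unoriented percolation. *J. Stat. Phys.* 114 (2004).

[KN1] G. Kozma and A. Nachmias, The Alexander-Orbach conjecture holds in high dimensions. *Invent. Math.* 178 (2009).

[KN2] G. Kozma and A. Nachmias, Arm exponents in high dimensional percolation. *J. Amer. Math. Soc.* 24 (2011).

[LG] J.-F. Le Gall, *Spatial Branching Processes, Random Snakes and Partial Differential Equations*. Birkhäuser, 1999.

[Li1] S. Lin, The harmonic measure of balls in critical Galton-Watson trees with infinite variance offspring distribution. arXiv:1405.1583.

[Li2] S. Lin, Typical behavior of the harmonic measure in critical Galton-Watson trees. arXiv:1502.05584.

[LPP] R. Lyons, R. Pemantle and Y. Peres, Ergodic theory on Galton-Watson trees: speed of random walk and dimension of harmonic measure. *Ergodic Theory Dynam. Systems* 15 (1995).

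[Ma] N. G. Makarov, On the distortion of boundary sets under conformal mappings. *Proc. London Math. Soc.* 51 (1985).

[PS] R. Panis and B. Schapira, Sharp bounds on the half-space two-point function for high-dimensional Bernoulli percolation. arXiv:2512.13624.
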